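\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\hM}{\widehat M}
\newcommand{\hR}{\widehat{\mathcal R}}
\newcommand{\Mtf}{M^{\mathrm{tf}}}
\newcommand{\RH}{\mathbf{RH}}
\newcommand{\ii}{\sqrt{-1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\pardeg}{pardeg}
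\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Riemann--Hilbert correspondence over stable curves]{Moduli of Stable Parabolic Connections and the Riemann--Hilbert Correspondence over Stable Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a smooth pointed curve and arbitrary local exponents, the Riemann--Hilbert correspondence from the moduli space of stable parabolic connections to the character variety is proper, surjective and bimeromorphic. This is due to Inaba, Iwasaki and Saito in rank two and genus zero, and to Inaba in general. We remove the assumption that the curve is smooth. Both moduli spaces are extended over the Deligne--Mumford boundary, the first as a smooth variety with a relative logarithmic symplectic form. The correspondence extends, and it is proper, surjective and bimeromorphic on the total space and on every fiber. We deduce a necessary and sufficient condition, in terms of traces of monodromy, for connections on degenerating curves to have limits. We also deduce the Painlev\'e property of the isomonodromic flows up to and including their fixed singularities.
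\end{abstract}

\maketitle

\section{Introduction}

\subsection{The purpose}

The main theorem of \cite{IIS} concerns stable parabolic connections of rank two on $\mathbf P^1$. It says that passing to monodromy is a proper, surjective and bimeromorphic map, even for resonant or reducible exponents. Inaba \cite{In} proved the same in higher rank and genus. Isomonodromic flows are constant on the monodromy side, so properness gives their Painlev\'e property.

Both theorems need a smooth curve with distinct marked points. They give no information at the fixed singularities of the isomonodromy equations, such as $t\to0,1,\infty$ for Painlev\'e VI. This leaves three questions.
\begin{itemize}
\item Does the moduli space extend over stable curves, with a smooth total space and a symplectic form?
\item What is the monodromy of a limit connection, and does the main theorem remain true for it?
\item Which sequences of connections on degenerating curves have limits? Is bounded monodromy enough?
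\end{itemize}
We answer them in all ranks and genera and for all exponents.

\subsection{The framework}

Fix $r\ge2$, $g\ge0$ and $n\ge1$. As in \cite{In}, assume $rn-2r-2>0$ if $g=0$, and $n\ge2$ if $g=1$. Put
\[
2d=2r^2(g-1)+nr(r-1)+2 .
\]
Fix exponents $\lambda=(\lambda^{(i)}_j)$, $1\le i\le n$, $0\le j<r$, whose sum is an integer. Let $C$ be a smooth curve of genus $g$ and $D=t_1+\dots+t_n$ a reduced divisor. A \emph{parabolic connection} is a bundle $E$ of rank $r$ with a connection $\nabla:E\to E\otimes\omega_C(D)$ and complete flags $E|_{t_i}=l^{(i)}_0\supset\dots\supset l^{(i)}_r=0$ such that
\begin{equation}\label{eq:res}
(\res_{t_i}\nabla-\lambda^{(i)}_j)\,l^{(i)}_j\subset l^{(i)}_{j+1}.
\end{equation}
Stability is defined by generic weights $\alpha^{(i)}_0<\dots<\alpha^{(i)}_{r-1}<\alpha^{(i)}_0+1$, where $\alpha^{(i)}_j$ belongs to $l^{(i)}_j/l^{(i)}_{j+1}$. The setting of \cite{IIS} is $g=0$, $r=2$, $n\ge4$.

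Let $T$ be a connected quasi-projective variety, \'etale over the stack $\overline{\mathcal M}_{g,n}$ of stable pointed curves. For $g=0$ one may take $T=\overline M_{0,n}$. Let $\cC\to T$ be the universal curve and $T^\circ\subset T$ the locus of smooth curves. Over $T^\circ$ we have the moduli space $M$ of stable parabolic connections. We also have the analytic family $\mathcal R$ of character varieties, with local eigenvalues $\exp(-2\pi\ii\lambda^{(i)}_j)$. All spaces of monodromy data, and their fibers, carry the reduced structure. We use the following known result.

\begin{Theorem}[\cite{IIS}, \cite{In}]\label{thm:known}
The map $M\to T^\circ$ is smooth with irreducible fibers of dimension $2d$. It has a relative symplectic form $\Omega$, and isomonodromic deformation gives an algebraic lifting of vector fields from $T^\circ$ to $M$. On every fiber, $\RH:M\to\mathcal R$ is proper, surjective and bimeromorphic. The irreducible connections with cyclic local monodromies are dense in every fiber.
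\end{Theorem}

Here a matrix is \emph{cyclic} if its eigenspaces are lines.

Both sides have to be modified at a node. On the neck $xy=q$, the parallel transport of $d+\sigma\,dx/x$ from $x=1$ to $y=1$ is $q^{-\sigma}$. So a convergent family of connections can have divergent monodromy. Conversely, constant monodromy forces the gluing parameter of the bundle to behave like $q^{\sigma}$, so vector bundles on stable curves are not enough. On the de Rham side we therefore insert chains of rational curves at the nodes. On the monodromy side we replace the transport across a neck by a sequence of linear relations, called a \emph{link} (Definition \ref{def:link}).

\subsection{Main results}

\subsubsection{The two moduli spaces}

\begin{Theorem}[Cf.\ \S\ref{sec:dR}]\label{thm:M}
There are a smooth irreducible quasi-projective variety $\hM$ and a morphism $\pi:\hM\to T$ with $\pi^{-1}(T^\circ)\simeq M$, with the following properties.
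\begin{enumerate}
\item $\hM\setminus M$ is a normal crossing divisor, and $\pi$ is logarithmically smooth with reduced fibers of pure dimension $2d$.
\item $\Omega$ extends to a closed, everywhere nondegenerate section of $\Omega^2_{\hM/T}(\log)$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}[Cf.\ \S\S\ref{sec:B}--\ref{sec:RH}]\label{thm:R}
The equivalence classes of semistable monodromy data form a Hausdorff complex space $\hR\to T$, whose restriction to $T^\circ$ is $\mathcal R$.
\end{Theorem}

\subsubsection{Surjectivity and properness over stable curves}

\begin{Theorem}[Cf.\ \S\ref{sec:proper}]\label{thm:main}
For every $\lambda$, the Riemann--Hilbert correspondence extends to a proper, surjective, bimeromorphic holomorphic map
\[
\RH:\hM\longrightarrow\hR
\]
over $T$. For every $t\in T$, smooth or nodal, the map $\RH_t:\hM_t\to\hR_t$ is also proper, surjective and bimeromorphic.
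\end{Theorem}

Thus $\RH$ is a resolution of singularities of $\hR$ carrying a relative logarithmic symplectic form. Surjectivity solves the Riemann--Hilbert problem with prescribed exponents on every stable curve.

\subsubsection{A compactness criterion}

The next form of properness involves only ordinary monodromy. Let $B\subset T$ be a small polydisc around a point $t_0$. Let $q_e$ be the smoothing parameters of the nodes $e$ of $C_{t_0}$. For $t\in B\cap T^\circ$, a choice of logarithms $\tau_e=\log q_e(t)$ identifies $C_t\setminus D$ with a fixed surface $\Sigma$. Write $\rho_{x,\tau}$ for the resulting representation of $\pi_1(\Sigma)$ given by $x\in M_t$. Let $i_e(\gamma)$ be the geometric intersection number of a loop $\gamma$ with the vanishing cycle of $e$.

\begin{Theorem}[Cf.\ \S\ref{sec:crit}]\label{thm:crit}
Let $X$ be a set of pairs $(x,\tau)$ lying over a compact subset of $B$, with $|\tau_e|\le K|\re\tau_e|$ for a constant $K$. The points $x$ form a relatively compact subset of $\hM$ if and only if there is an $N$ such that
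\begin{equation}\label{eq:crit}
\sup_{(x,\tau)\in X}\ |\Tr\rho_{x,\tau}(\gamma)|\,\prod_e|q_e|^{N\,i_e(\gamma)}<\infty
\qquad\text{for every }\gamma\in\pi_1(\Sigma).
\end{equation}
\end{Theorem}

If $C_{t_0}$ has no node, this is the properness theorem of \cite{IIS} and \cite{In}.

\subsection{The Painlev\'e property at the fixed singularities}

Complete the $q_e$ to coordinates $(q_e,w_a)$ on $B$.

\begin{Corollary}\label{cor:P}
\begin{enumerate}
\item The isomonodromic lifting extends to a homomorphism $\pi^*\Theta_T(-\log)\to\Theta_{\hM}(-\log)$.
\item The flows of the lifts of $q_e\partial/\partial q_e$ and $\partial/\partial w_a$, from any point of $\pi^{-1}(B)$, exist as long as their projections stay in $B$.
\item Every isomonodromic solution, restricted to a region $|\tau_e|\le K|\re\tau_e|$ over a compact subset of $B$, has compact closure in $\hM$.
\end{enumerate}
\end{Corollary}

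No assumption is made on the monodromy. It may be reducible, and it may have Jordan blocks around the vanishing cycles. Any number of nodes may form at once, at unrelated rates.

\subsection{Related works}

For smooth curves, the results of \cite{IIS} were developed further in \cite{In}, \cite{Ya}, \cite{IS1} and \cite{IS2}. Huang and Su \cite{HS} study another kind of infinity, where the curve is fixed and the monodromy diverges.

Simpson \cite{Si2} used logarithmic connections on degenerating curves to discuss the regularity of the nonabelian Gauss--Manin connection, and Corollary \ref{cor:P}(1) is a statement of that kind. Logarithmic Riemann--Hilbert correspondences between categories are due to Kato and Nakayama \cite{KN} and Ogus \cite{Og}. The description of connections by graded modules in Proposition \ref{prop:RH} is a relative form of Ogus's. Links are close to Osserman's linked Grassmannians \cite{Os}. For the local behavior of solutions in genus zero, see Jimbo \cite{Ji}, Bolibrukh \cite{Bo} and Guzzetti \cite{Gu}.

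The insertion of rational chains comes from Gieseker \cite{Gi}, Nagaraj and Seshadri \cite{NS} and Schmitt \cite{Sc}. It was applied to Higgs bundles in \cite{BBN}, and Das \cite{Da} constructed the logarithmic symplectic form there. Theorem \ref{thm:M} is the analogue for parabolic connections. The use of Langton's theorem goes back to \cite{IIS}. Counting points by the Frobenius formula is a standard method, see \cite{HLR}.

To our knowledge, the space $\hR$ and Theorems \ref{thm:main} and \ref{thm:crit} are new. The exponents are arbitrary but fixed throughout. The stability condition on nodal curves is chosen according to $\lambda$, and we make no claim about a family in which $\lambda$ varies.

\section{Moduli spaces of stable parabolic connections on stable curves}\label{sec:dR}

\subsection{Normalization of the exponents}

\begin{Lemma}\label{lem:norm}
Up to an algebraic isomorphism of $M$ over $T^\circ$ commuting with $\RH$, we may assume
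\[
0\le\re\lambda^{(i)}_0\le\dots\le\re\lambda^{(i)}_{r-1}<1,\qquad \alpha=\re\lambda+\epsilon\theta,
\]
where $\theta$ is fixed and $\epsilon>0$ is arbitrarily small.
\end{Lemma}

\begin{proof}
The flag at $t_i$ is equivalent to a chain of $\nabla$-stable lattices $E_k\supset E_{k+1}$, $k\in\Z$, with $E_0=E$ and $E_{k+r}=E_k(-t_i)$. Label the line $E_k/E_{k+1}$ by its exponent $\lambda_k$ and weight $\alpha_k$, where $\lambda_{k+r}=\lambda_k+1$ and $\alpha_{k+r}=\alpha_k+1$. Put $\theta_k=\alpha_k-\re\lambda_k$. By the residue theorem, the parabolic degree of a subconnection is the sum of $\theta_k$ over the labels occurring in it, taken over one period and all $i$.

If $\lambda_k\ne\lambda_{k+1}$, we may replace $E_{k+1}$, periodically, by the preimage of the other eigenline in $E_k/E_{k+2}$. This exchanges two labels. The operation is invertible and works in families. It does not change the labels occurring in a subconnection, whose image in $E_k/E_{k+2}$ is a sum of eigenlines.

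For small $\epsilon$, the numbers $\re\lambda_k+\epsilon\theta_k$ are distinct and their order is independent of $\epsilon$. Sort the labels into this order by finitely many periodic exchanges of neighbors which are in the wrong order. If $\lambda_k=\lambda_l$, then $\theta_k-\theta_l=\alpha_k-\alpha_l$, so this pair is already in the right order. Hence all the exchanges are allowed. Finally take for $E$ the largest lattice $E_k$ with $\re\lambda_k\ge0$. With the new weights, all parabolic degrees have been multiplied by $\epsilon$.
\end{proof}

We keep this normalization. As $\alpha$ was generic, we may perturb $\theta$ so that its entries are linearly independent over $\Q$.

\subsection{Parabolic degrees}

Let $(C,D)$ be a stable pointed curve with components $C_v$ and dualizing sheaf $\omega$. A parabolic connection on $C$ is a torsion-free sheaf $F$, of rank $r$ on every component, with a connection $\nabla:F\to F\otimes\omega(D)$ and flags satisfying \eqref{eq:res}. We require $\chi(F)=r(1-g)-\sum\lambda^{(i)}_j$.

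A \emph{subconnection} is a $\nabla$-stable subsheaf $F'$ with $F/F'$ torsion-free. Let $r_v$ be its rank on $C_v$, and let $m^{(i)}_j\in\{0,1\}$ be the dimension of its induced graded piece in $l^{(i)}_j/l^{(i)}_{j+1}$. Put
\begin{align*}
p(F')&=\frac{\sum_v r_v\deg\omega(D)|_{C_v}}{r(2g-2+n)}\in[0,1],\\
\pardeg_\alpha F'&=\chi(F')+\frac12\sum_v r_v\deg\omega|_{C_v}+\sum_{i,j}\alpha^{(i)}_jm^{(i)}_j .
\end{align*}
We call $F$ \emph{stable} if $\pardeg_\alpha F'<p(F')\pardeg_\alpha F$ for all $F'\neq0,F$.

Add a constant $\eta>0$ to all the weights at $t_1$. This has no effect on smooth curves. Put
\[
\delta(F')=\pardeg_{\re\lambda}F',\qquad
\mu(F')=\delta(F')+\eta\bigl(\rank_{t_1}F'-r\,p(F')\bigr).
\]
These numbers do not depend on the flags, and $\delta(F)=0$. We have
\[
\pardeg_\alpha F'-p(F')\pardeg_\alpha F=\mu(F')+\epsilon\sum_{i,j}\theta^{(i)}_j\bigl(m^{(i)}_j-p(F')\bigr).
\]
The function $\delta$ takes finitely many values modulo $\frac12\Z$, and the other terms take finitely many values. For $F'\ne0,F$ we have $0<p(F')<1$, so the last sum is nonzero. We may therefore fix $0<\epsilon\ll\eta\ll1$ so that the following hold.
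\begin{itemize}
\item[(S1)] Semistability is equivalent to stability.
\item[(S2)] If $F$ is stable, then $\mu(F')\le0$ for all $F'$. If $\mu(F')<0$ for all $F'\ne0,F$, then $F$ is stable.
\item[(S3)] If $F'\ne0,F$ and every $r_v$ is $0$ or $r$, then $\mu(F')\neq0$.
\end{itemize}

\subsection{Connections on torsion-free sheaves}

\begin{Proposition}\label{prop:tf}
Stable parabolic connections on the fibers of $\cC\to T$ have a fine moduli scheme $\Mtf$, quasi-projective over $T$.
\end{Proposition}

\begin{proof}
Simpson \cite[Theorem 4.7]{Si1} constructs quasi-projective moduli of stable pure $\Lambda$-modules with fixed Hilbert polynomial. Here $\Lambda$ is any sheaf of rings of differential operators, in the sense of \cite[\S2]{Si1}, on a projective family. We reduce to this result.

Without changing stability, assume that the weights lie in $\frac1h\Z$ with $h$ even. For $a\in\frac1h\Z$, let $F_a$ agree with $F$ outside $D$, and near $t_i$ with the largest lattice $E_k$ such that $\alpha_k\ge a$. Put $\mathbf F=\bigoplus_{-1/2<a\le1/2}F_a$.

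Let $\mathcal A\subset\mathrm{Mat}_h(\cO_\cC)$ consist of the matrices which are triangular along $D$. Let $\mathcal D$ be the enveloping algebra of the Lie algebroid $\omega(D)^{-1}$. Filter $\Lambda=\mathcal A\otimes\mathcal D$ by
\[
\Lambda_0=\cO_\cC,\qquad\Lambda_1=\mathcal A+\omega(D)^{-1},\qquad\Lambda_m=\Lambda_1^m .
\]
Since $[\Lambda_1,\cO_\cC]\subset\cO_\cC$, Simpson's axioms hold. The pure one-dimensional $\Lambda$-modules are the periodic chains of torsion-free sheaves with connection. Those of the form $\mathbf F$ are singled out by conditions on ranks and residues, which are closed in flat families.

Saturated submodules of $\mathbf F$ correspond to subconnections $F'$. With respect to $\omega(D)$, their Hilbert polynomials are
\[
m\longmapsto h\Bigl(\pardeg_\alpha F'+\bigl(m-\tfrac12\bigr)r(2g-2+n)\,p(F')\Bigr).
\]
So the two notions of stability agree. A universal family exists because scalars act with weight one on the line $l^{(1)}_{r-1}$.
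\end{proof}

We also use Langton's theorem. It says that a flat family of $\Lambda$-modules over a discrete valuation ring, with semistable generic fiber, can be modified along the special fiber so that this fiber becomes semistable. The proof in \cite[Theorem 2.B.1]{HL} applies with $\Lambda$-submodules in place of subsheaves; compare \cite[\S5]{La} and \cite[\S5.4]{IIS}.

\begin{Lemma}\label{lem:Langton}
Let $(F_s)_{s\in S}$ be an analytic flat family of parabolic connections on fibers of $\cC\to T$. Suppose that $s_\nu\to s$ and that all $F_{s_\nu}$ are stable. Then a subsequence of $[F_{s_\nu}]$ converges in $\Mtf$, even if $F_s$ is unstable.
\end{Lemma}

\begin{proof}
Near $s$, a twist of the family is a quotient of a trivial bundle. By relative GAGA it is induced from a Quot scheme, as in \cite[\S5]{Si1}. Connections and flags are parametrized by a scheme of finite type over this Quot scheme. So we may assume that the family is algebraic.

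Let $\Gamma\subset S\times\Mtf$ be the closure of the graph of the classifying map on the stable locus. The valuative criterion for $\Gamma\to S$ may be tested on discrete valuation rings whose generic point lies in this graph. It then holds by Langton's theorem and (S1). Hence $\Gamma\to S$ is proper.
\end{proof}

\subsection{Gieseker connections and the proof of Theorem \ref{thm:M}}

\begin{Definition}
Let $f:C'\to C_t$ be a contraction of chains of smooth rational curves to nodes, so that $\omega_{C'}=f^*\omega_{C_t}$. A \emph{Gieseker connection} is such an $f$ together with a parabolic connection on a vector bundle $E$ over $C'$, subject to three conditions:
\begin{enumerate}
\item $f^*f_*E\to E$ is surjective;
\item $\det E$ has positive degree on each contracted component;
\item $f_*E$ is torsion-free and is a stable parabolic connection.
\end{enumerate}
\end{Definition}

By (1), $R^1f_*E=0$. So in families $f_*E$ is flat and commutes with base change, and the three conditions are open.

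\begin{Proposition}\label{prop:G}
Gieseker connections have a fine moduli scheme $\hM$, and it satisfies Theorem \ref{thm:M}. The morphism $f_*:\hM\to\Mtf$ is projective, and is an isomorphism over the locus of vector bundles. The preimage of this locus is dense in every fiber $\hM_t$.
\end{Proposition}

\begin{proof}
\emph{Existence.} Let $\mathrm{Gr}\to\cC\times_T\Mtf$ be the scheme of rank $r$ locally free quotients of the universal sheaf $F$. A Gieseker connection defines a stable map from $C'$ to a fiber of $\mathrm{Gr}\to\Mtf$. By (1), sections of $E$ on a contracted component extend to the whole chain. With (2), this shows that the map embeds each contracted component. Hence it has no automorphisms.

Conversely, the stable maps which arise in this way are described by three locally closed conditions. The map to $\cC$ is a contraction of chains respecting the marked points. The map $F\to f_*E$ is an isomorphism. The connection preserves the kernel of $f^*F\to E$. So $\hM$ is a locally closed subscheme of the relative moduli space $\mathcal K$ of stable maps, which is projective over $\Mtf$ \cite{AO}. Where $F$ is locally free, $\mathrm{Gr}$ is the curve itself and $C'=C_t$.

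\emph{Smoothness.} Let $\mathfrak S$ be the stack of contractions $f:C'\to C_t$. The deformations of $(E,\nabla,l)$ over a given deformation of $C'$ are governed by the complex $\cF^0\to\cF^1$. Here $\cF^0$ is the sheaf of endomorphisms preserving the flags. The sheaf $\cF^1$ consists of the sections of $\mathcal End(E)\otimes\omega_{C'}(D)$ whose residues send each $l^{(i)}_j$ into $l^{(i)}_{j+1}$.

This complex is its own Serre dual. Stability gives $\mathbf H^0=\C$. Hence $\mathbf H^2\simeq\C$ by the trace, and $\dim\mathbf H^1=2-2\chi(\cF^0)=2d$. The trace of an obstruction is the obstruction for the determinant connection. It vanishes: line bundles on curves lift, a connection with the given residues exists by the residue theorem, and sections of $\omega_{C'}$ lift. So $\hM\to\mathfrak S$ is smooth of relative dimension $2d$.

Consider a curve $C'$ with $a_e+1$ nodes over each node $e$. Near it, $\mathfrak S$ is the quotient of
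\[
\{(t,u_{e,a})\mid u_{e,0}\cdots u_{e,a_e}=q_e(t)\text{ for all }e\}
\]
by the torus which rescales the $u_{e,a}$ and preserves these products. It follows that $\hM$ is smooth, that Theorem \ref{thm:M}(1) holds, and that $M$ is dense. In particular $\hM$ is irreducible. At a general point of a component of a fiber, at most one $u_{e,a}$ vanishes for each $e$. There $C'=C_t$.

In this chart, the relative logarithmic vector fields over $T$ are spanned by the torus action. So $\Theta_{\hM/T}(-\log)=\Theta_{\hM/\mathfrak S}$ is the bundle with fibers $\mathbf H^1$. Serre duality gives a nondegenerate pairing on it. Over $T^\circ$ this pairing is $\Omega$, so by density it is alternating and closed.

\emph{Projectivity.} It remains to show that $\hM$ contains the closure of $M$ in $\mathcal K$. Take a map $\operatorname{Spec}\C[[u]]\to\mathcal K$ with generic point in $M$. At a node of the special fiber, the induced family of stable curves is a surface $xy=u^m$, and $F$ is a reflexive sheaf on it. After completion, $F$ is a direct sum of ideals $(x,u^a)$ with $0\le a<m$; see \cite[Chapter 10]{Yo}.

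Blowing up $(x,u^a)$ with $a>0$ inserts one rational curve. The charts are $x'y=u^{m-a}$ and $xy'=u^a$. Let $f$ be the blow-up of all the ideals which occur. Then $E=f^*F/\text{torsion}$ is locally free, inherits the connection, and satisfies (2). Also $f_*E=F$, because $F$ is reflexive. This is a family of Gieseker connections. Since $\mathcal K$ is separated, it is the given family.
\end{proof}

\section{Moduli of monodromy data}\label{sec:B}

\subsection{Links}

\begin{Definition}\label{def:link}
Let $V^\pm$ be $r$-dimensional vector spaces with automorphisms $A^\pm$, and put $A=A^+\oplus A^-$. A \emph{link over} $q\in\C$ is a family of $A$-invariant subspaces $V(s)\subset V^+\oplus V^-$, $s\in\C$, such that:
\begin{enumerate}
\item $A-e^{2\pi\ii s}$ is nilpotent on $V(s)$;
\item $\diag(1,q)V(s)\subset V(s+1)$ and $\diag(q,1)V(s)\subset V(s-1)$;
\item for integers $k\gg0$, the space $V(s\pm k)$ projects isomorphically onto the generalized eigenspace of $A^\pm$ for $e^{2\pi\ii s}$;
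\item $\dim V(s)=\dim V(s+1)$.
\end{enumerate}
\end{Definition}

Choose $b\in\R$ such that no eigenvalue of $A$ has argument $2\pi b$. Write $A=\exp(2\pi\ii L)$, where the eigenvalues of $L$ have real parts in $(b,b+1)$. Put
\[
V_k=\bigoplus_{k<\re s-b<k+1}V(s).
\]
A link is then the same as a sequence of $r$-dimensional subspaces satisfying
\begin{equation}\label{eq:link}
\begin{gathered}
AV_k=V_k,\qquad\diag(1,q)V_k\subset V_{k+1},\qquad\diag(q,1)V_k\subset V_{k-1},\\
\det(z-A|_{V_k})\text{ is independent of }k,
\end{gathered}
\end{equation}
for which $V_N\to V^+$ and $V_{-N}\to V^-$ are isomorphisms for some $N$. We then say that the link has \emph{width} at most $N$. Such a link is determined by the $V_k$ with $|k|\le N$.

The links of width at most $N$ form a quasi-projective variety, which is open in the next one. A change of $b$ is a holomorphic change of coordinates, given by spectral projections. If $q\neq0$, then $V_k$ is the graph of $q^k\varphi$ for an isomorphism $\varphi:V^+\to V^-$ with $\varphi A^+=A^-\varphi$. If $q=0$, then $V_{\pm k}=V^\pm$ for $k>N$.

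\subsection{Monodromy data and their stability}\label{sec:data}

Fix $t_0\in T$ and a small polydisc $B$ around it, on which $|q_e|<\frac12$. Near a node $e$ of $C_{t_0}$, the family is the \emph{neck} $x_ey_e=q_e$, where $|x_e|,|y_e|<2$. Remove $D$ and the inner parts of the necks. What remains is topologically a product of $B$ with surfaces $\Sigma_v$, one for each component of $C_{t_0}$.

Given local systems on the $\Sigma_v$, let $V_e^+$ and $V^-_e$ be their fibers at $x_e=1$ and $y_e=1$. Let $A_e^+$ and $A_e^-$ be the inverses of the monodromies along $x_e=\exp(\ii\vartheta)$ and $y_e=\exp(-\ii\vartheta)$, $0\le\vartheta\le2\pi$.

\begin{Definition}
A \emph{monodromy datum} consists of a point $t\in B$, local systems of rank $r$ on the $\Sigma_v$ with the prescribed eigenvalues at each $t_i$, and a link over $q_e(t)$ for each $(V_e^\pm,A_e^\pm)$.
\end{Definition}

Monodromy data with a frame at a base point of each $\Sigma_v$ form a complex space $\cZ\to B$. The group $G=\prod_vGL_r$ acts on it.

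Let $W=(W_v)$ be a collection of local subsystems, with fibers $W_e^\pm\subset V_e^\pm$. Put $W_e=W_e^+\oplus W_e^-$ and
\begin{gather*}
\delta_{e,N}(W)=\sum_{|k|\le N}\Bigl(\dim(V_{e,k}\cap W_e)-\tfrac12\dim W_e\Bigr)-\re\Tr L_e|_{W_e^+}+\re\Tr L_e|_{W_e^-},\\
\mu_N(W)=\sum_e\delta_{e,N}(W)+\eta\bigl(\rank_{t_1}W-r\,p(W)\bigr).
\end{gather*}
Here $p(W)$ is defined by the ranks, as before.

If the width is at most $N$, then $\delta_{e,N+1}\le\delta_{e,N}$, with equality when $q_e=0$. Let $\delta_e$ and $\mu$ be the limits as $N\to\infty$. If $q_e\ne0$, then $\delta_e(W)$ is $0$ when $\varphi_eW_e^+=W_e^-$, and is $-\infty$ otherwise. The limits do not depend on $b$: when $b$ passes an eigenvalue, the shift of the index $k$ cancels the change in the traces.

A datum is \emph{semistable} if $\mu(W)\le0$ for all $W$. It is \emph{stable} if the inequality is strict for all proper nonzero $W$. Two semistable data are \emph{equivalent} if the closures of their orbits meet in the semistable locus $\cZ^{ss}$.

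\subsection{Construction of the moduli space}

\begin{Proposition}\label{prop:quot}
The set $\cZ^{ss}$ is open and has a categorical quotient $\hR_B$ by $G$ among complex spaces. The quotient is Hausdorff, and its points are the equivalence classes. The class of a stable datum is a single orbit. Locally on $\hR_B$, the quotient map is the restriction of an algebraic good quotient to an analytic open subset.
\end{Proposition}

\begin{proof}
Fix the characteristic polynomials of the $A_e^+$ at some datum, and choose the numbers $b$. Choose small disjoint discs around the distinct eigenvalues $\exp(2\pi\ii\,l_{e,a})$, where the $l_{e,a}$ are the eigenvalues of $L_e$. We first work on the open set where each disc contains the same number of eigenvalues as at this datum.

Let $Z_N$ be the algebraic variety parametrizing:
\begin{itemize}
\item values of the coordinates $(q_e,w_a)$, and framed local systems as above;
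\item $A_e^\pm$-invariant decompositions $V_e^\pm=\bigoplus_aV^\pm_{e,a}$, with summands of the prescribed dimensions;
\item subspaces $V_{e,k}$, $|k|\le N$, satisfying \eqref{eq:link}.
\end{itemize}
It is projective over the affine variety given by the first two items. We restrict to the open set where $t\in B$ and the eigenvalues on $V^\pm_{e,a}$ lie in the corresponding disc. This set is defined by invariant functions. On it the decompositions are the spectral ones. The data of width at most $N$ are cut out by a Zariski open set $Z_N^\circ\subset Z_N$.

By the determinant relation on each $\Sigma_v$, the sum of the trace terms in $\mu_N(W)$ takes finitely many values modulo $\Z$. If the discs are small, this sum therefore equals
\[
\sum_{e,a}\re l_{e,a}\,\bigl(\dim W_e^-\cap V^-_{e,a}-\dim W^+_e\cap V^+_{e,a}\bigr).
\]
So $\mu_N$ is a real linear combination of dimensions. Only finitely many dimension vectors occur. We may thus replace the coefficients by nearby rational numbers without changing any sign or any vanishing.

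Take the corresponding tensor product of determinant line bundles. It is ample, since each Pl\"ucker bundle has a positive coefficient and the other factors come from the affine base. A one-parameter subgroup of $G$ has a limit if and only if its filtration consists of local subsystems $W^m$. Its Mumford weight is then $-\sum_m\mu_N(W^m)$, computed with the rational coefficients. By the relative Hilbert--Mumford criterion \cite{GHH}, the semistable locus $Z_N^{ss}$ is given by $\mu_N\le0$. The limit of a semistable point is semistable exactly when all $\mu_N(W^m)$ vanish.

Let $Y_N\subset Z_N^{ss}$ be the union of those fibers of the good quotient which are contained in $Z_N^\circ$. This is a saturated open set. A point belongs to it if and only if the closed orbit in its fiber lies in $Z_N^\circ$. Since $\mu\le\mu_N$, all points of $Y_N$ are semistable data.

\emph{Every semistable datum lies in $Y_N$ for large $N$.} Take $N$ larger than its width, and so large that $\mu(W)=-\infty$ implies $\mu_N(W)<0$. The datum then lies in $Z_N^{ss}$. The closed orbit in its fiber is reached by a one-parameter subgroup with all $\mu_N(W^m)=0$. If $q_e\neq0$, then $\varphi_e$ identifies the filtrations, so its limit is invertible. If $q_e=0$, then $V_{e,\pm N}=V_e^\pm$ does not move. So the limit lies in $Z_N^\circ$.

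\emph{The set $Y_N$ is open and saturated in $Y_{N+1}$.} On $Y_N$ we have $\mu_{N+1}\le\mu_N\le0$. A one-parameter subgroup of weight zero at level $N+1$ thus has weight zero at level $N$, and its limit lies in $Y_N$. So the invariant open set $Y_N$ contains the closed orbit of every fiber of $Z^{ss}_{N+1}$ which it meets. It therefore contains that fiber.

The quotients of the $Y_N$ thus form an increasing sequence of open subspaces. The analytification of a good quotient is a universal categorical quotient \cite[\S5]{Si1}. So the spaces obtained from different discs and different $b$ glue. Two points either have different characteristic polynomials or lie in one chart. Hence the result is Hausdorff. For a stable datum and large $N$, only scalar one-parameter subgroups have weight zero, so its class is one orbit.
\end{proof}

Suppose that $q_e\ne0$, and choose $\tau_e=\log q_e$. We glue the local systems across the neck by
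\begin{equation}\label{eq:P}
P_e=\exp(-\tau_eL_e)\,\varphi_e:V_e^+\longrightarrow V_e^-,
\end{equation}
regarded as the transport along the path $x_e=\exp(u\tau_e)$, $0\le u\le1$. This map does not depend on $b$. The resulting local system on the curve does not depend on $\tau_e$. Over $B\cap T^\circ$ every datum is semistable, and \eqref{eq:P} identifies $\hR_B$ with $\mathcal R$ there.

\section{The Riemann--Hilbert correspondence}\label{sec:RH}

\subsection{The link of a connection}

Let $S\to B$ be a reduced complex space. Let $F$ be a flat family of connections over $S$, with torsion-free fibers of rank $r$ and with residue eigenvalues $\lambda^{(i)}_j$ at the $t_i$. On a neck, the vector field $\partial=x\partial_x-y\partial_y$ generates $\omega^{-1}$.

The flow $\exp(\ii\vartheta\nabla_\partial)$ is an action of $\R$ on $F$, covering the rotation $(x,y)\mapsto(e^{\ii\vartheta}x,e^{-\ii\vartheta}y)$. For small $\vartheta$ it is obtained by lifting $\nabla_\partial$ to a free module generating $F$ and solving a linear differential equation. At $\vartheta=2\pi$ we get an $\cO$-linear automorphism $A$ commuting with $\nabla$. Its fibers at $x=1$ and $y=1$ are $A^+$ and $A^-$.

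The fibers of $F$ are torsion-free, so $A$ is annihilated by the product of the characteristic polynomials of $A^+$ and $A^-$. Locally on $S$ we can therefore choose $b$ and define $L$ on $F$ by functional calculus. Then $\nabla_\partial-L$ generates an action of the circle. Let $V_k$ be the $\cO_S$-module of sections of weight $k$ on the neck, that is, of solutions of
\begin{equation}\label{eq:weight}
\nabla_\partial\sigma=(L+k)\sigma .
\end{equation}

\begin{Proposition}\label{prop:RH}
Evaluation at $x=1$ and $y=1$ embeds each $V_k$ as a subbundle of $V^+\oplus V^-$. The generalized eigenspaces of the $V_k$ satisfy conditions (1)--(3) of Definition \ref{def:link}.

Call $F$ \emph{balanced} if (4) also holds on every neck. Then framed balanced families over $S$, up to isomorphism, correspond bijectively to holomorphic maps $S\to\cZ$ over $B$. Flags satisfying \eqref{eq:res} correspond to flags invariant under the local monodromy, with ordered eigenvalues $\exp(-2\pi\ii\lambda^{(i)}_j)$.
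\end{Proposition}

\begin{proof}
Near a point of $S$ where $q\neq0$, the neck is an annulus. Equation \eqref{eq:weight} has trivial monodromy on it, and the first assertion is clear.

Consider a node over a point where $q=0$. Finite sums of weight vectors are dense, by Fourier expansion. By Nakayama's lemma, finitely many weight vectors generate $F$ near the node. The same holds for the module of relations. A function of weight $k$ lies in $\cO_Sx^k$ for $k\ge0$, and in $\cO_Sy^{-k}$ for $k\le 0$. So near the node, $F$ is the sheaf associated with a finitely presented graded module
\[
\bigoplus_{k\in\Z}V_k\qquad\text{over}\qquad\cO_S[x,y]/(xy-q).
\]
Solutions of \eqref{eq:weight} continue analytically, so this description holds on the whole neck. It commutes with base change.

Each $V_k$ is coherent. It is flat, because Fourier projection makes it a direct summand of the stalk of $F$. Hence it is locally free. On a fiber, a weight vector vanishing at $x=1$ and $y=1$ vanishes away from the node. It is then zero, since there is no torsion. So $V_k$ is a subbundle of $V^+\oplus V^-$.

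Multiplication by $x$ and by $y$ act as $\diag(1,q)$ and $\diag(q,1)$. This gives condition (2). On a nodal fiber and for $k\gg0$, a nonzero solution of \eqref{eq:weight} has a zero of high order on the $x$-branch, and a pole of high order on the $y$-branch. Hence $V_k=V^+$, and likewise $V_{-k}=V^-$. This is condition (3). The width is locally bounded on $S$, since bounding it is an open condition.

Conversely, a holomorphic family of links defines a graded module as above, flat over $\cO_S$. It is finitely generated, because $x:V_k\to V_{k+1}$ and $y:V_{-k}\to V_{-k-1}$ are bijective for $k\ge N$. Formula \eqref{eq:weight} defines a connection on the associated sheaf. The fibers are torsion-free, because $x$ and $y$ have no common kernel on $V^+\oplus V^-$.

Where $x\neq0$, this connection is $V^+\otimes\cO$ with $d+L\,dx/x$. Where $y\ne0$, it is $V^-\otimes\cO$ with $d-L\,dy/y$. So it glues to the connections given by the local systems on the $\Sigma_v$. The two constructions are inverse to each other.

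At the $t_i$ we use Deligne's extension \cite[II.5.4]{De}. Since $0\le\re\lambda^{(i)}_j<1$, the connection has a normal form $d+Q\,dz/z$, holomorphically in the parameters. The matrix $Q$ is a fixed polynomial in the monodromy $\exp(-2\pi\ii Q)$. This gives the uniqueness of the extension and the statement on flags.
\end{proof}

For $q\ne0$ and $\sigma\in V_0$, the section $x^{-L}\sigma$ is flat. So \eqref{eq:P} is indeed the parallel transport across the neck.

\subsection{Comparison of stability}

\begin{Lemma}\label{lem:deg}
Let $F$ be a balanced connection on $C_t$. Its subconnections $F'$ correspond bijectively to the collections $W$ with $\mu(W)>-\infty$, and $\mu(F')=\mu(W)$. Moreover $\chi(F)=r(1-g)-\sum\lambda^{(i)}_j$.
\end{Lemma}

\begin{proof}
The condition $\mu(W)>-\infty$ says that $W$ glues across the necks with $q_e\neq0$. Such a $W$ defines a subconnection whose weight spaces at the nodes are $V_{e,k}\cap W_e$. Every subconnection arises in this way.

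For large $N$, let $F''\subset F'$ be obtained by deleting the weights $|k|\le N$ at each node of $C_t$. It is the direct image of a bundle on the normalization. Its residues at the two preimages of $e$ are $L_e+N+1$ on $W_e^+$ and $-L_e+N+1$ on $W_e^-$. Let $g_v$ be the genera of the normalized components of $C_t$. Riemann--Roch and the residue theorem for $F''$ give
\begin{multline*}
\chi(F')+\sum_{i,j}\lambda^{(i)}_jm^{(i)}_j=\sum_vr_v(1-g_v)\\
+\sum_{q_e=0}\Bigl(\sum_{|k|\le N}\dim(V_{e,k}\cap W_e)-(N+1)\dim W_e-\Tr L_e|_{W^+_e}+\Tr L_e|_{W_e^-}\Bigr).
\end{multline*}
We also have
\[
\frac12\sum_vr_v\deg\omega|_{C_v}=\sum_vr_v(g_v-1)+\frac12\sum_{q_e=0}\dim W_e .
\]
Add the two identities and take real parts. This gives $\delta(F')=\sum_e\delta_e(W)$. The case $F'=F$ gives the last assertion.
\end{proof}

By Proposition \ref{prop:RH} and Lemma \ref{lem:deg}, the space $\hR_B$ corepresents the functor of balanced connections with $\mu\le0$, on reduced complex spaces. This remains true over open subsets of $B$. The functor does not depend on the choices made in \S\ref{sec:data}. Indeed, at a node, $V(s)$ is the generalized $s$-eigenspace of $\nabla_\partial$ on the completed stalk. Its dimension can be read off from the graded module of that stalk for the maximal ideal, and is independent of the coordinates. So the spaces $\hR_B$ glue to a space $\hR\to T$. This proves Theorem \ref{thm:R}.

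Apply the construction to the universal family $f_*E$ over $\hM$. The characteristic polynomials of $A$ on the $V_k$ agree over the dense subset $M$, hence everywhere. So the family is balanced. By (S2) its monodromy data are semistable. We obtain a holomorphic map $\RH:\hM\to\hR$. By \eqref{eq:P}, it extends the usual correspondence.

\section{Dimension estimates}\label{sec:dim}

By the dimension of a stack of local systems, or of monodromy data, we mean the dimension of the framed space minus that of the group of changes of frame.

\subsection{Local systems with flags}

\begin{Lemma}\label{lem:count}
Let $n'\ge1$ and $2g'-2+n'>0$. Consider local systems of rank $r$ on a surface of genus $g'$ with $n'$ punctures, together with an invariant complete flag at each puncture. For any fixed ordered eigenvalues, their stack has dimension at most
\[
r^2(2g'-2)+n'r(r-1)+1 .
\]
\end{Lemma}

\begin{proof}
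Let $X$ be the framed variety. By spreading out and the Lang--Weil estimate, it suffices to bound the number of its points over large finite fields $\mathbf F_\ell$. Put $H=GL_r(\mathbf F_\ell)$, with Borel subgroup $H_0$ and unipotent radical $U$. Let $h_i$ be the diagonal matrices of eigenvalues. The Frobenius formula gives
\[
|X(\mathbf F_\ell)|=|H|^{2g'-1}\bigl(|H/H_0|\,|U|\bigr)^{n'}\sum_{\varrho}(\dim\varrho)^{2-2g'-n'}\prod_{i}\Tr(h_i|\varrho^U),
\]
where $\varrho$ runs over the irreducible representations of $H$.

If $\varrho^U\ne0$, then $\varrho$ is one of at most $r!$ constituents of the representation induced from a character $(\psi_1,\dots,\psi_r)$ of $H_0/U$. In that case $\dim\varrho^U\le r!$. Suppose that exactly $m$ of the $\psi_j$ are distinct. There are $O(\ell^m)$ such characters. The representation $\varrho$ is then parabolically induced from a Levi subgroup with $m$ blocks \cite{Gr}, so $\dim\varrho\ge\ell^{m(m-1)/2}$. The sum over $\varrho$ is therefore
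\[
O\Bigl(\sum_{m=1}^r\ell^{\,m-m(m-1)/2}\Bigr)=O(\ell).
\]
Hence $\dim X\le r^2(2g'-1)+n'r(r-1)+1$.
\end{proof}

\subsection{Links over zero}

Take a link over $q=0$. Let $X_k=V_k\cap V^+$ and $Y_k=V_k\cap V^-$. Let $X'_k\subset V^+$ and $Y'_k\subset V^-$ be the projections of $V_k$. Then
\begin{equation}\label{eq:filt}
X_k\subset X_k'\subset X_{k+1},\qquad Y_{k}\subset Y'_{k}\subset Y_{k-1},
\end{equation}
and $V_k$ is the preimage of the graph of an $A$-equivariant isomorphism
\[
\psi_k:X'_k/X_k\longrightarrow Y'_k/Y_k .
\]
The last condition in \eqref{eq:link} says that $A$ has the same characteristic polynomial on $X_{k+1}/X'_k$ and on $Y_k/Y'_{k+1}$.

\begin{Lemma}\label{lem:smooth}
Every link over $0$ is a limit of links over $q\neq0$, if $A^\pm$ are allowed to vary.
\end{Lemma}

\begin{proof}
Choose bases of $V^\pm$ adapted to \eqref{eq:filt}, in which $A^\pm$ are triangular and the $\psi_k$ match basis vectors. Match the basis vectors of $X_{k+1}/X'_k$ with those of $Y_k/Y'_{k+1}$ so that matched vectors have equal diagonal entries. Add to $A^\pm$ small diagonal matrices with generic entries, equal on matched vectors. The same subspaces $V_k$ still form a link, and now $A^+$ has distinct eigenvalues.

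The link then splits into links of rank one. In rank one there is a $k_0$ with $V_k=V^-$ for $k<k_0$ and $V_k=V^+$ for $k>k_0$. Perturb $V_{k_0}$ to the graph of an isomorphism $\varphi$. The result is the limit, as $q\to0$, of the graphs of $q^{k-k_0}\varphi$.
\end{proof}

\subsection{The nodal fibers}

Let $\cZ'\to\cZ$ be the space of framed monodromy data with flags at the $t_i$, as in Proposition \ref{prop:RH}. This map is proper and surjective.

Suppose that $C_t$ has $\nu$ nodes and $c$ components. Let $\cE\subset(\C^\times)^{r\nu}$ be the set of ordered eigenvalues at the nodes which satisfy the determinant relation on every component. The dual graph is connected, so $\cE$ has pure dimension $r\nu-c+1$.

\begin{Proposition}\label{prop:dim}
For all $t\in B$ we have $\dim\cZ'_t-\dim G\le2d-1$. The inequality is strict for the locus where some ordering of the eigenvalues at the nodes lies in a given nowhere dense algebraic subset of $\cE$.
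\end{Proposition}

\begin{proof}
Glue across the necks with $q_e\ne0$. We obtain local systems on the $c$ components of $C_t$, and links over $0$ at the $\nu$ nodes. Fix the dimensions in \eqref{eq:filt}. Fix also the sum $\kappa$, over all nodes and all $k$, of the dimensions of the varieties of invariant complete flags in $X'_k/X_k$. This gives countably many strata.

Add to a datum invariant complete flags in all $V^\pm_e$, refining \eqref{eq:filt}. These can be chosen independently on the two sides, so the dimension increases by at least $2\kappa$. Next forget the $\psi_k$. The centralizer of an $m\times m$ matrix has dimension $m$ plus twice the dimension of its variety of invariant flags. So the second step decreases the dimension by at most $r\nu+2\kappa$.

What remains are local systems with complete flags at all punctures. Their eigenvalues on the two sides of a node agree up to order. By Lemma \ref{lem:count}, they form a stack of dimension at most
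\[
r^2(2g-2-2\nu)+(n+2\nu)r(r-1)+c+\dim\cE=2d-1-r\nu .
\]
This proves the bound. Replacing $\cE$ by a subset of smaller dimension proves the second assertion.
\end{proof}

\begin{Proposition}\label{prop:dense}
The subspace $\mathcal R$ is dense in $\hR$.
\end{Proposition}

\begin{proof}
Let $C_{t_0}$ have $\nu$ nodes and $c$ components, of geometric genera $g_v$. Take standard generators of the groups $\pi_1(\Sigma_v)$. In a chart of $\cZ'$, omit the $c$ relations among them. By Lemma \ref{lem:smooth}, the resulting space has pure dimension
\[
2r^2\sum_vg_v+nr(r-1)+2r^2\nu+\dim B .
\]
The relations impose at most $cr^2-1$ equations, because the product of their determinants is identically $1$. Since $\sum g_v=g-\nu+c-1$, every component of $\cZ'$ has dimension at least $2d-1+\dim G+\dim B$.

By Proposition \ref{prop:dim}, no component lies over $B\setminus T^\circ$. So the data over $T^\circ$ are dense in $\cZ'$. They are then dense in $\cZ$, in the open subset $\cZ^{ss}$, and in $\hR_B$.
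\end{proof}

Let $\hM^\sharp\subset\hM$ be the open set of connections on vector bundles over $C_t$ whose monodromy is irreducible on every component of $C_t$ and cyclic at every $t_i$.

\begin{Proposition}\label{prop:sharp}
The set $\hM^\sharp$ is dense in every fiber $\hM_t$.
\end{Proposition}

\begin{proof}
For smooth $C_t$ this is part of Theorem \ref{thm:known}. Let $C_t$ be nodal. By Proposition \ref{prop:G}, we may restrict to vector bundles on $C_t$. Their framed data form an open subset of $\cZ'_t$, of pure dimension $2d-1+\dim G$.

A local subsystem of rank $r'$ on a component, with $0<r'<r$, selects $r'$ eigenvalues at each of its punctures. These satisfy a determinant relation. Let $\cE_0\subset\cE$ be the set where one of the following holds:
\begin{itemize}
\item two eigenvalues at a node coincide;
\item $c\ge2$, and some selection satisfies its relation;
\item $c=1$, and some selection which differs on the two sides of a node satisfies its relation.
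\end{itemize}
Each of these equations can be destroyed by moving two eigenvalues at one node and keeping their product fixed. In the second case we use a node joining the given component to another one. So $\cE_0$ is nowhere dense. By Proposition \ref{prop:dim}, we may assume that the eigenvalues avoid $\cE_0$.

Each link now splits into $r$ links of rank one. As the sheaf is locally free, each of these contains exactly one graph of an isomorphism. Use these isomorphisms to glue across the nodes. This identifies a neighborhood of the datum with an open set of framed local systems with flags on the smooth surface $\Sigma$.

A subsystem of the glued local system defines a subconnection of constant rank with $\mu=0$. So stability on $C_t$ implies that the glued object is stable on a smooth curve. By Theorem \ref{thm:known}, after a small perturbation the glued local system is irreducible and has cyclic local monodromies.

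If $c\ge2$, the monodromy on each component is irreducible, by the choice of $\cE_0$. If $c=1$, a subsystem on the component selects the same eigenvalues on both sides of every node. It therefore glues to a subsystem on $\Sigma$, and is zero or everything.
\end{proof}

\section{Properness of the Riemann--Hilbert correspondence}\label{sec:proper}

\begin{Lemma}\label{lem:limit}
Let $x_\nu\in\hM$ lie over $B$. Suppose that, for suitable frames, their monodromy data converge in $\cZ$. Then a subsequence of $x_\nu$ converges in $\hM$.
\end{Lemma}

\begin{proof}
The map $\cZ'\to\cZ$ is proper, so we may assume that the data with flags converge in $\cZ'$. By Proposition \ref{prop:RH} and Lemma \ref{lem:deg}, the space $\cZ'$ carries an analytic flat family of parabolic connections. By Lemma \ref{lem:Langton}, a subsequence of the images of $x_\nu$ converges in $\Mtf$. Finally $\hM\to\Mtf$ is proper.
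\end{proof}

We use the following consequence of Kempf--Ness theory \cite{Ne}. Let a reductive group act on an affine variety, and let $z_\nu$ be a sequence whose image in the quotient converges. Then a subsequence of suitable translates of the $z_\nu$ converges. Indeed, the set of minimal vectors is proper over the quotient, and it meets the closure of every orbit.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Properness.} Suppose that $\RH(x_\nu)$ converges. By Proposition \ref{prop:quot} and the fact just recalled, a subsequence of the monodromy data converges in $\cZ^{ss}$, for suitable frames. Lemma \ref{lem:limit} applies.

\emph{Surjectivity.} The image of $\RH$ is closed, and it contains $\mathcal R$ by Theorem \ref{thm:known}. By Proposition \ref{prop:dense} it is all of $\hR$. Both properness and surjectivity pass to the fibers over $T$.

\emph{Bimeromorphy.} Let $\cZ^\sharp\subset\cZ^{ss}$ be the open set defined by the same conditions as $\hM^\sharp$. A subconnection of such a datum has rank $0$ or $r$ on every component. By (S3) the datum is stable. So $\cZ^\sharp$ is the preimage of an open subset of $\hR_B$, and its equivalence classes are single orbits. Let $\hR^\sharp\subset\hR$ be the union of these open subsets. Then $\RH^{-1}(\hR^\sharp)=\hM^\sharp$.

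A cyclic matrix has exactly one invariant flag with given ordered eigenvalues. The flag consists of kernels of polynomials in the matrix, of constant rank, so it varies holomorphically. Proposition \ref{prop:RH} thus gives a family of parabolic connections on vector bundles over $\cZ^\sharp$. They are stable by (S2). The classifying map descends to a holomorphic inverse $\hR^\sharp\to\hM^\sharp$.

By Proposition \ref{prop:sharp}, the set $\hM^\sharp$ is dense in every fiber. By surjectivity, so is $\hR^\sharp$. Hence $\RH$ and all $\RH_t$ are proper maps which are isomorphisms between dense open subsets. They are therefore bimeromorphic.
\end{proof}

\section{The compactness criterion and the isomonodromic flows}\label{sec:crit}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
The condition on $\tau_e$ gives
\begin{equation}\label{eq:twist}
\|\exp(\pm\tau_eL_e)\|\le|q_e|^{-K\|L_e\|}.
\end{equation}

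Suppose that the points $x$ lie in a compact subset of $\hM$. Cover it by finitely many small open sets with framed families of monodromy data. On each of them, the $L_e$ and the representations of the $\pi_1(\Sigma_v)$ are bounded, and the width is at most some $N_0$. The subspaces $V_{e,N_0}$ and $V_{e,-N_0}$ are the graphs of $q_e^{N_0}\varphi_e$ and $q_e^{N_0}\varphi_e^{-1}$. So these maps are bounded.

By \eqref{eq:P} and \eqref{eq:twist}, the maps $q_e^NP_e^{\pm1}$ are bounded for some $N$. Any loop $\gamma$ is freely homotopic to one crossing each neck $e$ exactly $i_e(\gamma)$ times. This gives \eqref{eq:crit}.

Conversely, assume \eqref{eq:crit} with $N$ a positive integer, and take a sequence in $X$. We may assume that its image in $B$ converges. Form a quiver with one vertex for each $\Sigma_v$. Attach to it the monodromies of a set of generators of each $\pi_1(\Sigma_v)$, their inverses, and the maps $q_e^NP_e^{\pm1}$.

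The invariants of quiver representations are generated by traces of oriented cycles \cite{LP}. A cycle representing $\gamma$ uses the arrows of $e$ at least $i_e(\gamma)$ times. So \eqref{eq:crit} bounds all invariants. After changing frames and passing to a subsequence, all these matrices converge.

Choose $b$ for the limits of the $A_e$. Then the $L_e$ converge. By \eqref{eq:P} and \eqref{eq:twist}, the maps $q_e^{N_1}\varphi_e^{\pm1}$ are bounded for some $N_1$. If $q_e$ has a nonzero limit, a subsequence of $\varphi_e$ converges to an isomorphism.

Suppose that $q_e\to0$. The graph of $q_e^k\varphi_e$ tends to $V_e^+$ for $k>N_1$, and to $V_e^-$ for $k<-N_1$. The finitely many other graphs converge in the Grassmannian along a subsequence. The conditions \eqref{eq:link} are closed, so the limit is a link. Thus the monodromy data converge in $\cZ$, and Lemma \ref{lem:limit} applies.
\end{proof}

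\begin{proof}[Proof of Corollary \ref{cor:P}]
On $\cZ$, let $\partial/\partial w_a$ act by moving $t$ only. Lift the flow $q_e\mapsto\exp(\tau)q_e$ of $q_e\partial/\partial q_e$ by
\begin{equation}\label{eq:flow}
V_{e,k}\longmapsto\diag\bigl(1,\exp(\tau(L_e+k))\bigr)V_{e,k},
\end{equation}
leaving the local systems and the other links unchanged. These holomorphic flows are defined as long as $t$ stays in $B$, also when $q_e=0$. They preserve \eqref{eq:link}, commute with $G$, and preserve every $\mu(W)$. So they descend to $\hR_B$. By \eqref{eq:P} they keep $P_e$ constant. Hence they are the isomonodromic flows over $T^\circ$.

Through the isomorphism $\hM^\sharp\simeq\hR^\sharp$, the isomonodromic lifting thus extends over $\hM^\sharp$ to a homomorphism of logarithmic tangent bundles. By Proposition \ref{prop:sharp}, the set $\hM^\sharp$ meets every component of the divisor $\hM\setminus M$. So the lifting is a rational homomorphism of vector bundles on a smooth variety, with no pole along any divisor. It is therefore regular. This proves (1).

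By continuity, $\RH$ maps integral curves of the lifted fields to orbits of the flows above. Over a compact set of times, such an orbit is compact. By Theorem \ref{thm:main}, the integral curve stays in a compact subset of $\hM$, and so it can be continued. This proves (2).

Along an isomonodromic solution, $\Tr\rho_{x,\tau}(\gamma)$ is constant. So (3) is the case $N=0$ of Theorem \ref{thm:crit}.
\end{proof}

\end{document}
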